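# The sharp Markov property of Brownian and Lévy sheets in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all open sets $D\subset(0,\infty)^N$ for which the $N$-parameter Brownian sheet has Lévy's sharp Markov property. The property holds exactly when the *oblique points* of $\partial D$ form a set of $(N-1)$-dimensional Hausdorff measure zero. No regularity of $D$ is assumed. The same sets form the largest class for which all Lévy sheets are sharp Markov. For $N\ge3$ we also prove that a Lévy sheet without Gaussian part is determined inside any bounded open set by its boundary values.

## 1. Introduction

Let $N\ge2$ and $T=(0,\infty)^N$. For an open set $D\subset T$ put
$$\Gamma=T\cap\partial D,\qquad D'=T\setminus\overline D,\qquad \chi=1_D .$$
For a random field $(X_t)_{t\in T}$, let $\mathcal F(A)$ be the completion of $\sigma(X_t:t\in A)$. Following Lévy [11], $X$ is **sharp Markov** for $D$ if $\mathcal F(D)$ and $\mathcal F(D')$ are conditionally independent given $\mathcal F(\Gamma)$.

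Balan and Ivanoff [1] state the basic question as follows: what is the largest class of sets for which all processes with independent increments are sharp Markov?

### Known results

Walsh [16] showed that the two-parameter Brownian sheet is not sharp Markov for a triangle. Russo [15] proved the property for two-parameter processes with independent increments and finite unions of rectangles. Dalang and Russo [3] studied domains bounded by monotone curves.

The strongest results are those of Dalang and Walsh, for $N=2$. In [4] they give sufficient conditions for general open sets. For Jordan domains they give a condition, the Maltese cross condition, which is necessary and sufficient for the Brownian sheet. In [5] they prove that planar jump processes satisfy, under mild assumptions, a suitably formulated sharp Markov property for all bounded open sets. Earlier results on point processes are in [2, 12].

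For $N\ge3$, the set-indexed theory [1, 8] treats finite unions of boxes $[0,t]$. I know of no earlier geometric characterization for general planar open sets, or in any dimension $N\ge3$.

### Results

An **additive sheet** is a field $X_t=M(1_{(0,t]})$, where
$$M(\phi)=\int\phi\,\sigma\,dW+\int_{|y|\le1}\phi(s)y\,\widetilde\Pi(ds,dy)+\int_{|y|>1}\phi(s)y\,\Pi(ds,dy).$$
Here $W$ is white noise, $\Pi$ is an independent Poisson measure on $T\times(\mathbb R\setminus\{0\})$ with intensity $ds\,n(s,dy)$, and $\widetilde\Pi$ is its compensated version. We assume that
$$w(s)=\sigma(s)^2+\int(1\wedge y^2)\,n(s,dy)$$
is integrable on bounded sets. Up to a drift, which does not affect the $\sigma$-fields, these are the processes with independent increments and absolutely continuous characteristics. A **Lévy sheet** has $\sigma$ and $n$ independent of $s$. The Brownian sheet has $\sigma=1$ and $n=0$.

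Write $[N]=\{1,\dots,N\}$ and $h_I=(h_i)_{i\in I}$.

**Definition.** A point $p\in\Gamma$ is **oblique** if there is a unit vector $\nu$, whose support $I=\{i:\nu_i\ne0\}$ has at least two elements, with the following property. For every $\delta>0$ and all sufficiently small $h\in\mathbb R^N$,
$$\nu\cdot h>\delta|h_I|\ \Rightarrow\ p+h\in D,\qquad \nu\cdot h<-\delta|h_I|\ \Rightarrow\ p+h\in D'. \tag{1}$$
We denote the set of oblique points by $\operatorname{Obl}(D)$.

When $I=[N]$, this says that $\Gamma$ has a tangent hyperplane at $p$, with $D$ on one side and $D'$ on the other. When $I\neq[N]$ it says more, because (1) has $|h_I|$ in place of $|h|$. In particular, $p+h\in\Gamma$ for all small $h$ with $h_I=0$.

Let $\mathcal H^{k}$ denote Hausdorff outer measure.

**Theorem 1.** *For every $N\ge2$ and every open $D\subset T$, the following are equivalent.*

1. *$\mathcal H^{N-1}(\operatorname{Obl}(D))=0$.*
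2. *Every additive sheet is sharp Markov for $D$.*
3. *The Brownian sheet is sharp Markov for $D$.*
4. *Some Lévy sheet with $\sigma\ne0$ is sharp Markov for $D$.*

The set $D$ may be unbounded, may have infinitely many components, and may have a boundary of positive volume. No moment assumption is made on $X$.

**Theorem 2.** *Let $N\ge3$, let $D\subset T$ be bounded and open, and let $X$ be a Lévy sheet with $\sigma=0$. Then $\mathcal F(D)\subset\mathcal F(\Gamma)$.*

This inclusion fails for $N=2$. The boundary of a square reveals the coordinates of the Poisson points inside it, but not how they are paired.

Together, the two theorems settle Lévy's problem for all Lévy sheets and all bounded open sets when $N\ge3$.

**Corollary.** *Let $N\ge3$ and let $D$ be bounded and open. A Lévy sheet is sharp Markov for $D$ if and only if $\sigma=0$ or $\mathcal H^{N-1}(\operatorname{Obl}(D))=0$.*

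The main step towards Theorem 1 is deterministic.

**Theorem 3.** *Suppose $\mathcal H^{N-1}(\operatorname{Obl}(D))=0$. Let $B=(0,b)^N$ and $g\in L^1(B)$, and suppose that $f(t)=\int_{(0,t]}g$ vanishes on $\Gamma\cap B$. Then*
$$\chi(t)f(t)=\int_{(0,t]}\chi g\qquad\text{for all }t\in B .$$

The link between Gaussian Markov properties and truncation in the Cameron–Martin space is classical [10, 13, 14]. Splitting the noise into inside and outside parts follows [4, 15], and detecting jumps on the boundary follows [2, 5].

The new ingredient is the proof of Theorem 3. If the identity fails, we take a mixed derivative of lowest order $m$ that obstructs it, and a largest set of coordinates involved. We then show that $\chi f$ rescales to a multiple of $(\nu\cdot h)_+^m$ at many boundary points. These points are oblique.

## 2. Two lemmas

**Lemma 4.** *Let $\gamma\in L^1((0,b)^2)$ and $G(x,y)=\int_0^x\!\int_0^y\gamma$. Put $G_1(x,y)=\int_0^y\gamma(x,s)\,ds$ for a.e. $x$ and $G_2(x,y)=\int_0^x\gamma(s,y)\,ds$ for a.e. $y$, with arbitrary values elsewhere. Let $Z=\{G=0,\ G_1\neq0\}$. Call a set negligible if its projection on the $x$-axis is null.*

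*(a) For a.e. $x$, the set $\{y:(x,y)\in Z\}$ is countable.*

*(b) A subset of $Z$ whose projection on the $y$-axis is null is negligible.*

*(c) At all points of $Z$ outside a negligible set, $G$ is differentiable with gradient $(G_1,G_2)$, and $G_2\ne0$.*

*Proof.* Apply Lebesgue's differentiation theorem to the Bochner integrable map $x\mapsto G_1(x,\cdot)\in C[0,b]$. For $x$ outside a null set $N_1$,
$$G(x+h,y)-G(x,y)=hG_1(x,y)+o(h)\quad\text{uniformly in }y .$$
The symmetric statement holds for $y$ outside a null set $N_2$. So $G$ is differentiable, with gradient $(G_1,G_2)$, whenever $x\notin N_1$ and $y\notin N_2$. Discard the points of $Z$ with $x\in N_1$.

Let $\omega(y)=\int_{(0,b)\times(0,y)}|\gamma|$. If $(x,y)\in Z$ and $(x',y')$ is a sufficiently close zero of $G$, then
$$\tfrac12|G_1(x,y)|\,|x'-x|\le|G(x',y')-G(x,y')|=|G(x,y)-G(x,y')|\le|\omega(y)-\omega(y')| .$$
Hence $Z$ is a countable union of sets $Z'$, on each of which $|x-x'|\le C|\omega(y)-\omega(y')|$ for some constant $C$. Each $Z'$ lies in a graph $x=\psi(y)$, where $\psi$ is a Lipschitz function of $\omega$. In particular $\psi$ is absolutely continuous.

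An absolutely continuous function takes almost every value finitely often, and it maps null sets to null sets. This proves (a) and (b).

By (b), we may discard the points of $Z'$ for which $y\in N_2$, or $\psi'(y)$ does not exist, or $y$ is isolated in the projection of $Z'$. At the remaining points $G_1\psi'+G_2=0$. Since $\psi(\{\psi'=0\})$ is null, (c) follows. ∎

For a box $R$, let $\Delta_R$ denote the mixed difference, that is, the alternating sum over the vertices of $R$. Mixed differences determine a function only up to sums of functions of fewer variables. The next lemma shows that the constraint $uv=0$ removes this ambiguity at every point.

**Lemma 5.** *Let $\ell$ be an affine function on $\mathbb R^m$ with all $m$ slopes nonzero. Let $P=c\,\ell^m$ with $c\ne0$, and let $P_\pm=P\,1_{\{\pm\ell>0\}}$. Suppose that $u_n,v_n$ are Borel functions with $u_nv_n=0$, and that for every box $R$,*
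$$\Delta_Ru_n\to\Delta_RP_+,\qquad \Delta_Rv_n\to\Delta_RP_- .$$
*Then $u_n\to P_+$ and $v_n\to P_-$ at every point.*

*Proof.* By reflection we may assume that all slopes are positive. Put $e_n=u_n-P_+$ and $e_n'=v_n-P_-$, and fix $q\in\mathbb R^m$. We prove the following claim by induction on $|S|$, for $S\subset[m]$:

> $e_n(q_S,\cdot)$ and $e'_n(q_S,\cdot)$ tend to $0$ locally in measure on $\mathbb R^{[m]\setminus S}$.

For $S=[m]$ this means convergence at $q$.

Assume the claim for all proper subsets of $S$. Consider the box with opposite corners $(\tilde a,a)$ and $(q_S,a')$, where $\tilde a\in\mathbb R^S$. At each vertex that uses a coordinate of $\tilde a$, the induction hypothesis shows that $e_n$ and $e'_n$ tend to $0$ locally in measure in $(\tilde a,a,a')$. The remaining vertices therefore give
$$\Delta_{[a,a']}e_n(q_S,\cdot)\to0,\qquad\Delta_{[a,a']}e'_n(q_S,\cdot)\to0 \tag{2}$$
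locally in measure in $(a,a')$. If $S=[m]$, this is the claim. Otherwise let $d=m-|S|\geq1$, and suppress $q_S$ from the notation.

Let $Q\subset\{\ell<0\}$ be a closed cube in $\mathbb R^d$, and let $Z_n=Q\cap\{v_n=0\}$. Let $Y_n$ be the set of $(a,a')\in Q^2$ such that all $2^d$ vertices of $[a,a']$ lie in $Z_n$. On $Y_n$,
$$\Delta_{[a,a']}e_n'=-\Delta_{[a,a']}P .$$
The right side does not depend on $n$. It is nonzero for a.e. $(a,a')\in Q^2$, because the $d$-fold mixed derivative of $P$ has no zero on $Q$. So (2) gives $|Y_n|\to0$.

The standard box inequality, obtained by $d$ applications of Cauchy–Schwarz, gives
$$|Y_n|/|Q|^2\ge(|Z_n|/|Q|)^{2^d}.$$
Thus $|Z_n|\to0$. On $Q\setminus Z_n$ we have $u_n=0=P_+$. Hence $e_n\to0$ locally in measure on $\{\ell<0\}$.

Now let $a'$ range over an arbitrary cube. Let $a$ range over a cube with coordinates so negative that every vertex of $[a,a']$ other than $a'$ lies in $\{\ell\le-1\}$. Then (2) shows that $e_n(a')\to0$ in measure. The argument for $e_n'$ is symmetric. ∎

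## 3. Proof of Theorem 3

### 3.1. Notation

Write $J+j=J\cup\{j\}$ and $J-j=J\setminus\{j\}$. An *$l$-line* is the intersection of $B$ with a line parallel to the $l$-th axis. A set is *$l$-null* if almost every $l$-line misses it. Every $\mathcal H^{N-1}$-null set is $l$-null.

Take $g$ Borel. For $J\subsetneq[N]$ put
$$f_J(t)=\int_{(0,t_{J^c}]}g(t_J,s)\,ds$$
if $g(t_J,\cdot)$ is integrable, and $f_J(t)=0$ otherwise. Put $f_{[N]}=g$. Then $f_\emptyset=f$, and $f_J$ is Borel and continuous in $t_{J^c}$. For $l\notin J$, the function $f_J$ is the primitive of $f_{J+l}$ on almost every $l$-line.

For $\emptyset\ne J\subsetneq[N]$, the map
$$\Phi_J:\ t_J\mapsto f_J(t_J,\cdot)\in C([0,b]^{J^c})$$
is Bochner integrable. So almost every $t_J$ is a Lebesgue point of $\Phi_J$. Put $M_J(t_J)=\|\Phi_J(t_J)\|_\infty$.

Let $j\ne l$ and $L\subset[N]\setminus\{j,l\}$, and put $Z_{L,j}=\{f_L=0,\ f_{L+j}\ne0\}$. Lemma 4, applied in the planes parallel to the $j$-th and $l$-th axes, and Fubini's theorem give:

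* **(Z1)** Almost every $l$-line meets $Z_{L,j}$ in a countable set.
* **(Z2)** Every $j$-null subset of $Z_{L,j}$ is $l$-null.
* **(Z3)** Outside an $l$-null subset of $Z_{L,j}$, the function $f_L$ is differentiable in $(t_j,t_l)$ with gradient $(f_{L+j},f_{L+l})$, and $f_{L+l}\ne0$.

The measurability needed here is standard. The lines that meet a Borel set, and those that meet it uncountably often, form analytic sets. Every $j$-null set lies in a Borel $j$-null set.

### 3.2. The lowest obstruction

Put $u=\chi f$ and $v=(1-\chi)f$. Since $f=0$ on $\Gamma$, both functions are continuous. Moreover $\{u\ne0\}\subset D$ and $\{v\neq0\}\subset D'$.

Call $p\in B$ an *$l$-crossing* if, on the $l$-line through $p$, there is no neighbourhood of $p$ on which $\chi$ is a.e. constant. The set $C_l$ of $l$-crossings is a Borel subset of $\Gamma$, and it is closed on each $l$-line. On an interval without crossings, $\chi$ is a.e. constant.

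Call a pair $(J,l)$ with $l\notin J$ *bad* if $C_l\cap\{f_J\ne0\}$ is not $l$-null.

Suppose $(J,l)$ is not bad. On almost every $l$-line, $\chi$ is then a.e. constant on each component of $\{f_J\neq0\}$. Also $f_{J+l}=0$ a.e. on $\{f_J=0\}$. An absolutely continuous function stays absolutely continuous when it is replaced by zero on some components of its nonzero set. So $\chi f_J$ agrees a.e. with the primitive of $\chi f_{J+l}$ in direction $l$.

Let $m$ be the least value of $|J|$ over bad pairs, with $m=N$ if there is no bad pair. Iterating the last observation gives, for $|J|\le m$,
$$u(t)=\int_{(0,t_J]}(\chi f_J)(s,t_{J^c})\,ds\qquad\text{for a.e. }t . \tag{3}$$
If there is no bad pair, then (3) with $J=[N]$, together with continuity, proves the theorem.

**Assume from now on that a bad pair exists.** We will show that $\mathcal H^{N-1}(\operatorname{Obl}(D))>0$, which is a contradiction.

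Since $f=0$ on $\Gamma$, we have $1\le m\le N-1$. If $|J|=m$ and $R$ is a box in the coordinates $J$, then (3) and continuity give
$$|\Delta_Ru(\cdot,t_{J^c})|\le\int_RM_J\qquad\text{for every }t_{J^c}. \tag{4}$$
Both (3) and (4) also hold for $v$, with $1-\chi$ in place of $\chi$.

Call a pair $(A,l)$, with $l\notin A$ and $|A|\ge m$, *admissible* if the set
$$E(A,l)=C_l\cap\{f_J\ne0\text{ for all }J\subset A\text{ with }|J|=m\}$$
is not $l$-null. Admissible pairs exist. Fix one with $|A|$ maximal, and put $I=A+l$. Then $|I|\ge m+1\ge2$.

Write $t=(x,z)$ with $x=t_I$ and $z=t_{I^c}$. Write $x=(x',y)$ with $x'=t_A$ and $y=t_l$. If $I=[N]$, the variable $z$ is absent. An *$m$-set* will mean a subset of $I$ with $m$ elements.

### 3.3. Half-spaces in the slices

Let $E=E(A,l)$. Let $L\subset A$ have $m-1$ elements, and let $j\in A\setminus L$. By minimality of $m$, we have $E\subset Z_{L,j}$ up to an $l$-null set. After removing a Borel null set of $l$-lines from $E$, we may therefore assume the following.

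* **(E1)** $E$ meets every $l$-line in a countable set.
* **(E2)** For all such $L$ and $j$, the function $f_L$ vanishes on $E$. At each point of $E$ it is differentiable in $(t_j,t_l)$, with both partial derivatives nonzero.
* **(E3)** For each $p\in E$ and each $m$-set $J$, we have $f_J(p)\ne0$, and $p_J$ is a Lebesgue point of $\Phi_J$.

Here (E1) follows from (Z1). Property (E2) and the first part of (E3) follow from (Z3). For the second part of (E3), choose $j\in I\setminus J$. The points of $E$ where it fails form a $j$-null set. This set is $l$-null, either because $j=l$ or by (Z2).

On an $l$-line that meets $E$, the set $E$ is relatively open in $C_l$. So it is locally compact and countable. By Baire's theorem it contains a point that is isolated in $C_l$ on that line. Near this point, $\chi$ equals $0$ a.e. on one side and $1$ a.e. on the other.

By countable decomposition, there are rationals $\alpha<\beta$ and a set $K$ of lines $(x',z)$, of positive measure, such that each of these lines contains a point $(x',\varphi(x',z),z)\in E$ with $\alpha<\varphi<\beta$ and
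$$\chi(x',y,z)=1_{\{y>\varphi(x',z)\}}\quad\text{for a.e. }y\in(\alpha,\beta).$$
The inequality may instead be reversed on all these lines, which only changes the sign of $\nu$ below. Since $\varphi=\beta-\int_\alpha^\beta\chi\,dy$, we can take $K$ and $\varphi$ Borel. By Lusin's theorem we may shrink $K$ so that it is compact and $\varphi$ is continuous on it.

By (E2) and continuity, for each $j\in A$ the difference quotients of $\varphi$ in direction $j$, taken within $K$, have a finite nonzero limit. So for each $z$, the function $\varphi(\cdot,z)$ has nonzero approximate partial derivatives a.e. on the section $K_z$.

By Stepanov's theorem, a measurable function is approximately differentiable at almost every point where all its approximate partial derivatives exist, and these derivatives form its approximate gradient [7, 3.1.4]. Hence, for each $z_0$ and a.e. $x_0'\in K_{z_0}$, the point $x_0=(x_0',\varphi(x'_0,z_0))$ satisfies
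$$\chi(x_0+rh,z_0)\to1_{\{\nu\cdot h>0\}}\quad\text{in }L^1_{\rm loc}(\mathbb R^I,dh)\text{ as }r\downarrow0, \tag{5}$$
where $\nu\in\mathbb R^I$ is a unit vector with no zero coordinate.

### 3.4. The slices do not move

For an open box $V$ with rational vertices and closure in $(0,b)^{I^c}$, let
$$G_V=\{x: f_J(x,z)\ne0\text{ for all }z\in\overline V\text{ and all $m$-sets }J\}.$$
This set is Borel, by continuity in $z$.

Let $l'\notin I$. By maximality of $|A|$, the pair $(I,l')$ is not admissible. So $C_{l'}\cap(G_V\times V)$ is $l'$-null. It follows that for a.e. $x\in G_V$, all distributional partial derivatives of $\chi(x,\cdot)$ vanish on $V$. Thus there is a function $\chi_V$ with
$$\chi(x,z)=\chi_V(x)\quad\text{a.e. on }G_V\times V .$$

Call $z$ *typical* if it satisfies both of the following conditions:

* $\chi(\cdot,z)=\chi_V$ a.e. on $G_V$, for every such box $V$ containing $z$;
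* for every $m$-set $J$, identity (3) and its analogue for $v$ hold at $(x,z)$ for a.e. $x$.

Almost every $z$ is typical.

Fix $p=(x_0,z_0)\in E$ satisfying (5), with $z_0$ typical. Put $c_J=f_J(p)\neq0$ for each $m$-set $J$. Choose $V\ni z_0$ so small that
$$|f_J(p_J,x_{I\setminus J},z)|>|c_J|/2$$
for all $m$-sets $J$, all $z\in\overline V$ and all $x$ near $x_0$. Such an $x$ belongs to $G_V$ as soon as $\|\Phi_J(x_J)-\Phi_J(p_J)\|_\infty<|c_J|/2$ for all $m$-sets $J$. By (E3), $x_0$ is therefore a density point of $G_V$.

Let $r_n\to0$ be positive, let $x_n=x_0+o(r_n)$, and let $z_n\to z_0$ be typical. For large $n$ we have $\chi(\cdot,z_n)=\chi(\cdot,z_0)$ a.e. on $G_V$. Also
$$|f_J(x,z_n)-c_J|\le\|\Phi_J(x_J)-\Phi_J(p_J)\|_\infty+|f_J(p_J,x_{I\setminus J},z_n)-c_J| .$$
Together with (5) and (E3), this gives, for each $m$-set $J$,
$$(\chi f_J)(x_n+r_nh,z_n)\to c_J1_{\{\nu\cdot h>0\}},\qquad M_J\big((x_n)_J+r_nh_J\big)\to M_J(p_J), \tag{6}$$
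both in $L^1_{\rm loc}(dh)$. In the same way, $(1-\chi)f_J$ rescales to $c_J1_{\{\nu\cdot h<0\}}$.

### 3.5. The point $p$ is oblique

Fix an $m$-set $J$ and put
$$P(h)=\frac{c_J\,(\nu\cdot h)^m}{m!\prod_{j\in J}\nu_j},\qquad P_\pm=P\,1_{\{\pm\nu\cdot h>0\}}.$$
We claim that for arbitrary sequences $0<r_n\to0$, $h_n\to h^*$ in $\mathbb R^I$, and $z_n\to z_0$,
$$r_n^{-m}u(x_0+r_nh_n,z_n)\to P_+(h^*),\qquad r_n^{-m}v(x_0+r_nh_n,z_n)\to P_-(h^*). \tag{7}$$

Since $u$ and $v$ are continuous, we may perturb $z_n$ and assume that it is typical. Put $x_n=x_0+r_n(h_n-h^*)$ and
$$u_n(h)=r_n^{-m}u(x_n+r_nh,z_n),\qquad v_n(h)=r_n^{-m}v(x_n+r_nh,z_n),$$
extended by zero where undefined.

Fix a box $R\subset\mathbb R^J$. For $\xi\in\mathbb R^{I\setminus J}$ let $\psi_n(\xi)=\Delta_Ru_n(\cdot,\xi)$. By (3) and (6), $\psi_n$ converges in $L^1_{\rm loc}$ to the continuous function
$$\psi(\xi)=c_J\,\big|\{s\in R:\nu\cdot(s,\xi)>0\}\big|=\Delta_RP_+(\cdot,\xi).$$

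Suppose that $\xi$ and $\xi'$ differ only in coordinate $i$. Choose $j\in J$, and consider the $m$-set $J'=J-j+i$. Then $\psi_n(\xi)-\psi_n(\xi')$ is the difference of two mixed differences of $u_n$ in the coordinates $J'$. Both are taken over the box $R_{J-j}\times[\xi_i,\xi_i']$. Applying (4) and (6) to $J'$, and changing one coordinate at a time, we obtain
$$|\psi_n(\xi)-\psi_n(\xi')|\le C|\xi-\xi'|+o(1),$$
uniformly for $\xi,\xi'$ in a bounded set. Averaging over $\xi'$ in a small ball around $\xi$ shows that $\psi_n(\xi)\to\psi(\xi)$ for *every* $\xi$. The same argument applies to $v_n$.

Lemma 5 now applies to $u_n(\cdot,h^*_{I\setminus J})$ and $v_n(\cdot,h^*_{I\setminus J})$. This proves (7).

Extend $\nu$ by zeros to $\mathbb R^N$. Suppose that the first implication in (1) fails at $p$ for some $\delta>0$. Then there are points $(x_0+r_nh_n,z_n)\notin D$ tending to $p$, with $r_n>0$, $|h_n|=1$ and $\nu\cdot h_n>\delta$. Along a subsequence $h_n\to h^*$, and $P_+(h^*)\ne0$. But $u$ vanishes at these points, contradicting (7). The second implication follows in the same way from $v$. Hence $p$ is oblique.

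We have shown that for a.e. $z$ and a.e. $x'\in K_z$, the line $(x',z)$ contains an oblique point. Since $|K|>0$, the set $\operatorname{Obl}(D)$ is not $l$-null. So it has positive $\mathcal H^{N-1}$ measure, and this contradiction proves Theorem 3. ∎

## 4. Proof of Theorem 1

The implications 2 ⇒ 3 ⇒ 4 are immediate.

### 4.1. Proof that 1 implies 2

Fix $t\in T$ and a cube $B=(0,b)^N$ containing $t$. Let $\lambda(ds)=(1+w(s))\,ds$ on $B$, and put
$$k_t=(\chi-\chi(t))\,1_{(0,t]}.$$

Suppose that $\phi\in L^2(\lambda)$ is orthogonal to $1_{(0,s]}$ for all $s\in\Gamma\cap B$. Theorem 3 applies to $g=\phi\,(1+w)\in L^1(B)$, and it says that $\phi$ is orthogonal to $k_t$. So $k_t$ lies in the closed span of $\{1_{(0,s]}:s\in\Gamma\cap B\}$ in $L^2(\lambda)$.

The linear map $M$ is continuous from $L^2(\lambda)$ to convergence in probability. For its first two terms this follows from the $L^2$ isometry. The third term is a finite sum over points whose intensity is at most $\lambda$. Hence $M(k_t)$ is $\mathcal F(\Gamma)$-measurable.

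Write $X=Y+Y'$, where
$$Y_t=M(\chi1_{(0,t]}),\qquad Y'_t=M((1-\chi)1_{(0,t]}).$$
The fields $Y$ and $Y'$ are independent. We have just shown that $Y_t$ is $\mathcal F(\Gamma)$-measurable for $t\notin D$, and that $Y_t'$ is $\mathcal F(\Gamma)$-measurable for $t\in D$. For $t\in\Gamma$, so is $Y'_t=X_t-Y_t$. Therefore
$$\mathcal F(\Gamma)=\sigma(Y_t:t\notin D)\vee\sigma(Y'_t:t\in D\cup\Gamma)$$
up to null sets.

Two independent $\sigma$-fields remain conditionally independent given the join of a subfield of each. So $Y$ and $Y'$ are conditionally independent given $\mathcal F(\Gamma)$. Finally,
$$\mathcal F(D)\subset\sigma(Y)\vee\mathcal F(\Gamma),\qquad \mathcal F(D')\subset\sigma(Y')\vee\mathcal F(\Gamma).$$
Thus $X$ is sharp Markov for $D$.

### 4.2. Proof that 4 implies 1

Assume $\mathcal H^{N-1}(\operatorname{Obl}(D))>0$. We construct a Cameron–Martin function that vanishes on $\Gamma$ and whose truncation to $D$ is a singular shift.

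**Uniform cones.** Let $p$ be oblique, with $\nu$ and $I$ as in (1), and let $\varepsilon_i=\operatorname{sign}\nu_i$. For a small rational $\theta>0$, consider the open cone
$$C=\{h\in\mathbb R^I:\varepsilon_ih_i>-\theta|h|\text{ for all }i\in I\}.$$
On $C$ we have $\nu\cdot h>\delta|h|$ for some $\delta>0$. So there is a rational $r>0$ such that $p+(h,\zeta)\in D$ and $p-(h,\zeta)\in D'$ whenever $h\in C$, $|h|<r$ and $|\zeta|<r$.

By countable subadditivity, some set $E\subset\operatorname{Obl}(D)$ of positive measure has common data $I,\varepsilon,\theta,r$ and diameter less than $r/10$. We may also assume that its $2r$-neighbourhood lies in $T$. Fix $(x^0,z^0)\in E$ and put
$$\Omega=\{|x-x^0|<r/2\}\times\{|z-z^0|<r/2\}.$$
Let $K$ be the closure of the projection of $E$ on $\mathbb R^I$. Since $C$ is open, for all $a\in K$ and $(x,z)\in\Omega$ we have
$$x-a\in C\Rightarrow(x,z)\in D,\qquad x-a\in-C\Rightarrow(x,z)\in D'. \tag{8}$$

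Applying (8) at midpoints shows that the difference $h$ of two distinct points of $K$ lies in neither $C$ nor $-C$. So at least two coordinates of $h$ have absolute value at least $\theta|h|$. Hence deleting any one coordinate is a bi-Lipschitz map on $K$.

Let $\mu$ be the restriction of $\mathcal H^{|I|-1}$ to $K$. This measure is finite. Its marginal on $\mathbb R^J$ has a bounded density for every nonempty $J\subsetneq I$. It is nonzero, since otherwise $K\times\mathbb R^{I^c}\supset E$ would be a Lipschitz image of a null subset of $\mathbb R^{N-1}$.

**The shift.** Put $\eta_i(x,a)=1\{\varepsilon_i(x_i-a_i)>0\}$ and
$$U_+(x)=\int\prod_{i\in I}\eta_i\,\mu(da),\qquad U_-(x)=-\int\prod_{i\in I}(\eta_i-1)\,\mu(da).$$
Both functions are continuous. Write $\partial_J=\prod_{j\in J}\partial_j$, in the sense of distributions. The bounds on the marginals of $\mu$ show that $\partial_JU_\pm$ is a bounded function for $J\subsetneq I$. Moreover
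$$\partial_IU_+=-\partial_IU_-=\Big(\prod_{i\in I}\varepsilon_i\Big)\mu .$$

Choose $\rho=\rho_1(x)\rho_2(z)\in C_c^\infty(\Omega)$ with $\rho_1=1$ near $K$ and $\rho_2\not\equiv0$. Put
$$f=\rho\,(U_++U_-),\qquad u=\rho\,U_+ .$$
By (8), $f=0$ on $\Gamma$ and $u=\chi f$.

By the Leibniz rule, $\partial_{[N]}f$ is bounded with compact support. So $f$ is a Cameron–Martin function of the Brownian sheet. On the other hand, $u(t)=\kappa((0,t])$, where $\kappa=\partial_{[N]}u$ is a finite signed measure with nonzero singular part $\pm\mu\otimes(\partial_{I^c}\rho_2)\,dz$.

**The contradiction.** Let $X$ be a Lévy sheet with $\sigma\ne0$, and suppose that it is sharp Markov for $D$. Restrict all fields to a countable set $\Lambda$ that contains the rational points of $T$ and a dense subset of $\Gamma$. Let $\xi,\gamma,\xi'$ be the restrictions of $X$ to $\Lambda\cap D$, $\Lambda\cap\Gamma$, $\Lambda\cap D'$. By stochastic continuity they generate $\mathcal F(D)$, $\mathcal F(\Gamma)$, $\mathcal F(D')$.

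The Cameron–Martin theorem, applied to the Gaussian part, gives $\operatorname{Law}(X+f)\ll\operatorname{Law}(X)$. Hence
$$\operatorname{Law}(\xi+u,\gamma)\ll\operatorname{Law}(\xi,\gamma).$$
By the sharp Markov property, the conditional law of $\xi'$ given either of these pairs is the same kernel, and it depends only on $\gamma$. Since $u=0$ off $D$, it follows that
$$\operatorname{Law}(X+u)\ll\operatorname{Law}(X). \tag{9}$$

Choose a compact Lebesgue-null set $S\subset T$ with $\kappa(S)\ne0$. Let $S_n$ be the union of the half-open dyadic cubes of side $2^{-n}$ that meet $S$. Then $S_n\downarrow S$.

The sum of the increments of $X$ over these cubes is $M(1_{S_n})$. It tends to $0$ in probability, and hence almost surely along a deterministic subsequence. Along that subsequence, the corresponding sum for $X+u$ tends to $\kappa(S)\ne0$. This contradicts (9). ∎

## 5. Proof of Theorem 2

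**Paths.** Write the atoms of $\Pi$ as $(p,y)$. For a suitable sequence $\epsilon_k\downarrow0$ and constants $c_k$, a version of $X$ is almost surely the locally uniform limit of
$$X_t^{(k)}=\sum_{|y|>\epsilon_k}y\,1_{\{p\le t\}}-c_k\,t_1\cdots t_N . \tag{10}$$
This follows from Cairoli's $L^2$ maximal inequality [9], once $\int_{|y|\le\epsilon_k}y^2\,n(dy)\le4^{-k}$; see also [6].

Call the $i$-th coordinates $p_i$ of the atoms the *$i$-levels* of $\Pi$. Almost surely, distinct atoms have distinct $i$-levels for each $i$. By uniform convergence, for every $q\in T$,
$$t\mapsto X_t-\sum_{(p,y):\ p_i=q_i\text{ for some }i}y\,1_{\{p\le t\}}\quad\text{is continuous at }q. \tag{11}$$

Let $\Gamma_0$ be a countable dense subset of $\Gamma$ that contains a boundary point of each component of $D$. Let $\Pi'$ be a conditionally independent copy of $\Pi$ given $(X_t)_{t\in\Gamma_0}$, and let $X'$ be its sheet. Then $F=X-X'$ vanishes on $\Gamma_0$.

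It suffices to prove that $F=0$ at the rational points of $D$. Indeed, a variable that equals its conditionally independent copy is measurable for the completed conditioning field, and $X$ is stochastically continuous.

**Almost sure properties.** The function $t\mapsto t_i$ has only countably many local extreme values on $\Gamma$. Almost surely, no $i$-level of $\Pi$ or $\Pi'$ is such a value, or is rational, or is a coordinate of a point of $\Gamma_0$. In particular:

* **(G1)** If $q\in\Gamma$ and $q_i$ is an $i$-level of $\Pi$ or $\Pi'$, then $\Gamma_0$ accumulates at $q$ from both sides of the hyperplane $\{t_i=q_i\}$.

Fix $i$ and rational values for the other $N-1$ coordinates. Let $t(a)$ be the point with these coordinates and with $t_i=a$. For $t(a)\in D$ and $l\neq i$, let $q^l(a)\in\Gamma$ be the first point outside $D$ on the ray from $t(a)$ in the positive $l$-th direction. It exists because $D$ is bounded. Its $l$-th coordinate $\tau_l(a)$ is a Borel function of $a$.

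Call $a$ *$l$-isolated* if $q^l(a)$ is isolated in the intersection of $\Gamma$ with the line through $q^l(a)$ in direction $i$. This is a Borel condition. Each value of $\tau_l$ is taken at only countably many $l$-isolated $a$. So for distinct $i,l,l'$, the analytic set
$$\{(\tau_l(a),\tau_{l'}(a)):a\text{ is $l$-isolated}\}$$
has countable vertical sections and is Lebesgue-null. The graph of $\tau_l$ is also null.

For $j\ne j'$, a fixed null subset of the plane almost surely contains no pair consisting of a $j$-level and a $j'$-level of $\Pi$. This follows from the first and second factorial moment formulas for $\Pi$. Hence the following hold almost surely, for all the countably many choices above, and for each of $\Pi$ and $\Pi'$ separately:

* **(G2)** If $a$ is an $i$-level, then $\tau_l(a)$ is not an $l$-level.
* **(G3)** There is no $l$-isolated $a$ for which $\tau_l(a)$ is an $l$-level and $\tau_{l'}(a)$ is an $l'$-level.

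**$F$ has no jumps in $D$.** Suppose that $F$ jumps in direction $i$ at some $t\in D$, and let $a=t_i$. On the hyperplane $\{s_i=a\}$, the jump of $F$ in this direction is
$$\Theta(s)=y\,1_{\{p\le s\}}-y'\,1_{\{p'\le s\}}.$$
Here $(p,y)$ and $(p',y')$ are the atoms of $\Pi$ and $\Pi'$ with $i$-level $a$. A term is omitted if there is no such atom.

By slightly increasing the other coordinates of $t$, we may assume that they are rational. Then $t=t(a)$, and we write $q^l=q^l(a)$. By (11), (G1) and the vanishing of $F$ on $\Gamma_0$,
$$\Theta(q^l)=0\quad\text{unless $\tau_l(a)$ is an $l$-level of $\Pi$ or of $\Pi'$}. \tag{12}$$

*Case 1: both atoms exist.* By (G2) and (12), $\Theta(q^l)=0$ for every $l\ne i$. If $p\le t$ and $p'\le t$, then $\Theta$ is constant on each ray. Otherwise we may assume that $p\le t$ and $p'_j>t_j$ for some $j\ne i$. Then $\Theta$ is constant on the ray in any direction $l\notin\{i,j\}$, and such an $l$ exists because $N\ge3$. In both situations $\Theta(t)=0$, a contradiction.

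*Case 2: only one atom exists,* say $(p,y)$. Then $\Theta=y\neq0$ on every ray. By (G2) and (12), for every $l\ne i$ the number $\tau_l(a)$ is an $l$-level of $\Pi'$ and not of $\Pi$. By (11), near $q^l$ we have
$$F(s)=F_0(s)+y\,1_{\{s_i\ge a\}}-c\,1_{\{s_l\ge\tau_l(a)\}},$$
where $c$ is a constant and $F_0$ is continuous at $q^l$.

Suppose that $a$ is not $l$-isolated. Then points of $\Gamma$ with $s_l=\tau_l(a)$ tend to $q^l$ from one side of $\{s_i=a\}$. By (G1), each of them is approached by $\Gamma_0$ from both sides of $\{s_l=\tau_l(a)\}$. Since $F=0$ on $\Gamma_0$, this forces $c=0$. Applying (G1) at $q^l$ in direction $i$ then forces $y=0$, which is false.

So $a$ is $l$-isolated. Choosing two distinct directions $l,l'\ne i$ now contradicts (G3) for $\Pi'$.

**Conclusion.** Consider an axis-parallel segment in $D$. The fields $X$ and $X'$ have the same jumps along it. So $X^{(k)}$ and $X'^{(k)}$ have the same increment along it for every $k$, by (10). Hence $F$ is constant on the segment, and therefore on each component of $D$.

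The boundary of each component contains a point of $\Gamma_0$. There $F$ vanishes, and it is continuous by (11). Thus $F=0$ on $D$. ∎

## 6. Examples

Call $D$ a *Markov set* if it satisfies the conditions of Theorem 1.

**The plane.** An open set in the quadrant fails to be a Markov set exactly when, on a subset of its boundary of positive length, the boundary has a tangent that is neither horizontal nor vertical, with $D$ on one side and $D'$ on the other.

**Rough graphs.** Let $D=\{t\in T:t_N<\varphi(t_1,\dots,t_{N-1})\}$, with $\varphi$ positive and continuous. The boundary contains no segment in direction $N$, so $\nu_N\ne0$ at every oblique point. Hence $\varphi$ is differentiable there, with nonzero gradient. Over its points of differentiability, the graph of $\varphi$ is a countable union of Lipschitz graphs. So $D$ is a Markov set whenever the set where $\nabla\varphi$ exists and is nonzero is Lebesgue-null. In particular, every nowhere differentiable $\varphi$ gives a Markov set.

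**Smooth and convex sets.** Let $D$ be convex or a $C^1$ domain. Then $D$ is a Markov set if and only if the normal to $\Gamma$ is a coordinate direction wherever it exists.

Sufficiency is clear. For necessity, choose a point whose normal has a support $I$ of maximal size, and suppose $|I|\ge2$. The normal is continuous on the set where it exists, so nearby normals have support exactly $I$. Locally, $\Gamma$ is then the graph of a Lipschitz function that does not depend on $t_{I^c}$. Almost all points of this graph are oblique.

Consequently, among nonempty open convex sets with compact closure in $T$, the Markov sets are exactly the axis-parallel boxes.

**Slices do not decide the property.** Let $N=3$. Let $c\ge0$ be continuous and nondecreasing, with $c'=0$ a.e., and put
$$D=\{t\in T:t_2<t_1+c(t_3)\}.$$
Every slice $t_3=\text{const}$ is bounded by a line of slope one, so no slice is a planar Markov set.

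By the discussion of graphs, the oblique points with $\nu_3\ne0$ form an $\mathcal H^2$-null set. A point $p\in\Gamma$ is oblique with $\nu_3=0$ exactly when $c$ is constant near $p_3$. Hence $D$ is a Markov set if and only if $c$ is strictly increasing.

This example also shows that $|h_I|$ cannot be replaced by $|h|$ in (1).

## References

1. R. M. Balan and B. G. Ivanoff, A Markov property for set-indexed processes, *J. Theoret. Probab.* 15 (2002); arXiv:math/0412350.
2. E. Carnal and J. B. Walsh, Markov properties for certain random fields, in *Stochastic Analysis: Liber Amicorum for Moshe Zakai*, Academic Press, 1991, 91–110.
3. R. C. Dalang and F. Russo, A prediction problem for the Brownian sheet, *J. Multivariate Anal.* 26 (1988), 16–47.
4. R. C. Dalang and J. B. Walsh, The sharp Markov property of the Brownian sheet and related processes, *Acta Math.* 168 (1992), 153–218.
5. R. C. Dalang and J. B. Walsh, The sharp Markov property of Lévy sheets, *Ann. Probab.* 20 (1992), 591–626.
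6. R. J. Adler, D. Monrad, R. H. Scissors and R. Wilson, Representations, decompositions and sample function continuity of random fields with independent increments, *Stochastic Process. Appl.* 15 (1983), 3–30.
7. H. Federer, *Geometric Measure Theory*, Springer, 1969.
8. B. G. Ivanoff and E. Merzbach, Set-indexed Markov processes, in *Stochastic Models (Ottawa, 1998)*, CMS Conf. Proc. 26, 2000.
9. D. Khoshnevisan, *Multiparameter Processes*, Springer, 2002.
10. H. Künsch, Gaussian Markov random fields, *J. Fac. Sci. Univ. Tokyo Sect. IA Math.* 26 (1979), 53–73.
11. P. Lévy, *Processus stochastiques et mouvement brownien*, Gauthier-Villars, 1948.
12. E. Merzbach and D. Nualart, Markov properties for point processes on the plane, *Ann. Probab.* 18 (1990), 342–358.
13. L. D. Pitt, A Markov property for Gaussian processes with a multidimensional parameter, *Arch. Rational Mech. Anal.* 43 (1971), 367–391.
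14. Yu. A. Rozanov, *Markov Random Fields*, Springer, 1982.
15. F. Russo, Étude de la propriété de Markov étroite en relation avec les processus planaires à accroissements indépendants, *Séminaire de Probabilités XVIII*, Lecture Notes in Math. 1059, Springer, 1984.
16. J. B. Walsh, Propagation of singularities in the Brownian sheet, *Ann. Probab.* 10 (1982), 279–288.
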